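\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{fact}[thm]{Fact}
\setlist[enumerate]{label=(\alph*),topsep=2pt,itemsep=0pt}

\newcommand{\RR}{\mathbb R}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\MM}{\mathbb M}
\newcommand{\cS}{\mathcal S}
\newcommand{\cL}{\mathcal L}
\newcommand{\Ran}{\RR_{\mathrm{an}}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\vc}{vc}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\dcl}{dcl}
\DeclareMathOperator{\tp}{tp}
\def\Ind#1#2{#1\setbox0=\hbox{$#1x$}\kern\wd0\hbox to 0pt{\hss$#1\mid$\hss}
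\lower.9\ht0\hbox to 0pt{\hss$#1\smile$\hss}\kern\wd0}
\def\ind{\mathop{\mathpalette\Ind{}}\nolimits}

\title{On the shatter function of o-minimal set systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that in every weakly locally modular o-minimal structure, the shatter function of a definable set system is $\Theta(t^s)$ for an integer $s$. Basit and Tran proved this for expansions of ordered groups. Our theorem establishes one of the three parts of a conjecture of Chernikov on VC-density, and we disprove the other two. In $\Ran$, set systems with three parameters have infinitely many VC-densities, and a stable structure can define a set system of irrational VC-density.
\end{abstract}

\section{Introduction}

Let $\cS$ be a \emph{set system} on $V$, that is, a family of subsets of $V$. Its \emph{traces} on $A\subseteq V$ are the members of $\cS\cap A:=\{S\cap A:S\in\cS\}$. Its \emph{shatter function} and \emph{VC-density} are
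\[
\pi_\cS(t):=\max_{A\subseteq V,\ |A|=t}|\cS\cap A|
\qquad\text{and}\qquad
\vc(\cS):=\limsup_{t\to\infty}\frac{\log\pi_\cS(t)}{\log t}.
\]
We call $\cS=\{S_b\subseteq M^m:b\in Y\}$ \emph{definable} in a structure $M$, and \emph{parameterized} by $Y\subseteq M^n$, if $Y$ and $\{(a,b):b\in Y,\ a\in S_b\}$ are definable. Set systems are assumed nonempty, and o-minimal structures are densely ordered without endpoints.

Weak local modularity, recalled in Appendix~\ref{app}, is a model-theoretic notion of linearity. An o-minimal structure has this property exactly when it defines no real closed field. We determine the order of growth of all shatter functions in such structures.

\begin{thm}\label{thm:main}
Let $M$ be a weakly locally modular o-minimal structure, and let $\cS$ be a set system definable in $M$ and parameterized by $Y\subseteq M^n$. Then there is an integer $0\le s\le n$ such that
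\[\pi_\cS(t)=\Theta(t^s).\]
Moreover, $s$ is the grid rank of $\cS$ (Definition~\ref{def:grid}).
\end{thm}

The closest earlier result is due to Basit and Tran~\cite{BT}. They obtained $\pi_\cS(t)=\Theta(t^s)$ for semilinear set systems, and more generally whenever $M$ is as above and expands an ordered group. In that case a theorem of Loveys and Peterzil~\cite{LP} reduces the problem to an ordered vector space, where one can compute with linear inequalities. This reduction is unavailable for general $M$, which may carry no group at all or only local groups. Our proof does not use~\cite{BT} or~\cite{LP}.

Other combinatorial consequences of linearity, mainly for Zarankiewicz's problem, are obtained in~\cite{BCSTT,EP,CSt,Tong}. For VC-density in modules, see~\cite{ADHMS2}. Guingona and Hill~\cite{GH} showed that VC-density is an integer when it is measured only along indiscernible sequences.

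Theorem~\ref{thm:main} proves part (c) of the following conjecture.

\begin{conj}[Chernikov; see {\cite[Conjecture 1.3]{BT}}]\label{conj}
Let $\cS$ be definable in an NIP structure $M$ and parameterized by $Y\subseteq M^n$.
\begin{enumerate}
\item The number $\vc(\cS)$ is rational.
\item For o-minimal $M$, it lies in a finite set $\Delta(n)\subseteq[0,n]\cap\QQ$.
\item For weakly locally modular o-minimal $M$, it lies in $\{0,1,\dots,n\}$.
\end{enumerate}
\end{conj}

Point-line incidences over an ordered field give a set system of VC-density $4/3$. So shatter functions detect linearity in all o-minimal structures.

\begin{cor}\label{cor:char}
For an o-minimal structure $M$, the following are equivalent:
\begin{enumerate}
\item $M$ is weakly locally modular;
\item every definable set system has shatter function $\Theta(t^s)$ for some integer $s$;
\item every definable set system has integer VC-density.
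\end{enumerate}
\end{cor}

The other two parts of Conjecture~\ref{conj} are false. Put $K:=[0,1]\times[2,3]$. A function $f:K\to\RR$ determines a system of pairs of points in the plane,
\[
\cS_f:=\big\{\{(x,z),\ (y,z+f(x,y))\}:(x,y,z)\in K\times\RR\big\}.
\]
If $f$ is a polynomial, then $\cS_f$ is semialgebraic. If $f$ is \emph{entire}, meaning that it extends holomorphically to $\mathbb C^2$, then $\cS_f$ is definable in the o-minimal structure $\Ran$ of~\cite{DvdD}.

\begin{thm}\label{thm:an}
For every $\eps>0$ there is an entire $f$ with $1<\vc(\cS_f)<1+\eps$. Hence Conjecture~\ref{conj}(b) fails in $\Ran$ for every $n\ge3$. More precisely, let $\beta$ be the infimum of $\vc(\cS_f)$ over all polynomials $f$.
\begin{enumerate}
\item If $\beta=1$, then the values $\vc(\cS_f)$ with $f$ a polynomial accumulate at $1$.
\item If $\beta>1$, then every real $\gamma\in(1,\beta)$ equals $\vc(\cS_f)$ for some entire $f$.
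\end{enumerate}
\end{thm}

In particular, definable systems of pairs of points in the plane have densities outside $\{0,1,4/3,2\}$. The authors of~\cite{BT} remarked that they knew no such example. The recent disproof of the unit distance conjecture (see~\cite{UD}) gives a system of pairs with density in $(1,4/3]$, but a single value does not decide finiteness.

\begin{thm}\label{thm:stable}
For every irrational $\gamma\in(1,2)$, some stable structure defines a set system $\cS$ with $\pi_\cS(t)=\Theta(t^\gamma)$. Hence Conjecture~\ref{conj}(a) fails.
\end{thm}

This also answers the question of Aschenbrenner, Dolich, Haskell, Macpherson and Starchenko~\cite{ADHMS} on the rationality of VC-density in NIP theories.

We do not know which case of Theorem~\ref{thm:an} occurs. Two questions thus remain open: whether semialgebraic set systems with a fixed number of parameters can have infinitely many densities, and whether an o-minimal set system can have irrational density. At least one of them has a positive answer.

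\section{Proof overview and organization}

The proofs of the three theorems are independent of one another. They are assembled in Section~\ref{sec:proofs}. Appendix~\ref{app} fixes our model-theoretic conventions.

\subsection{Integer exponents}

For Theorem~\ref{thm:main}, we show that each trace on a finite set $A$ can be recovered, up to boundedly many choices, from $s$ elements of $A$. There are two steps.

In Section~\ref{sec:least} we add limit members to the set system and order the new parameters so that each trace has a least parameter. This is analogous to selecting a vertex of each cell in a hyperplane arrangement. The limit members supply the vertices at infinity.

In Section~\ref{sec:local} we work near a least parameter $b$. Each $a\in A$ imposes a condition on the parameter, and locally this condition depends only on certain functions of the parameter. These functions form a closed set $W_a$ in a modular geometry. The sets $W_a$ together determine $b$ up to equivalence in the order. If $W_{a_1},\dots,W_{a_k}$ generate their join irredundantly, modularity provides coordinates in which the $k$ conditions vary independently. This gives $\Omega(t^k)$ traces, so $k\le s$. The idea of extracting grids from weak local modularity appears in~\cite[Lemma 5.5]{BCSTT} and is also used in~\cite{BT}.

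\subsection{The counterexamples}

Section~\ref{sec:an} prepares the proof of Theorem~\ref{thm:an}. Every polynomial has density greater than $1$, whereas a sufficiently generic function has density $1$. If polynomial densities are bounded away from $1$, we can construct a limit of polynomials that retains finite configurations of a prescribed density and is generic elsewhere. The use of genericity is adapted from the work of Matou\v sek~\cite{Mat} and of Alon, Buci\'c and Sauermann~\cite{ABS} on unit distances in typical norms.

Section~\ref{sec:random} prepares the proof of Theorem~\ref{thm:stable}. In a model of the Shelah--Spencer theory, finite subgraphs have only linearly many edges. We use instead a disjoint union of the finite random graphs themselves. These graphs supply the irrational exponent, and the union inherits stability from their limit theory.

\section{Grids and least parameters}\label{sec:least}

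\subsection{Grid rank}

\begin{defn}\label{def:grid}
A set system $\cS$ on $V$ has a \emph{$k$-grid} if the following holds for every $T\ge1$. There are sets $A_1,\dots,A_k\subseteq V$ of size at most $T$, and for each $i$ a family $\mathcal F_i$ of $T+1$ subsets of $A_i$, such that for every $(F_1,\dots,F_k)\in\prod_i\mathcal F_i$ some $S\in\cS$ satisfies $S\cap A_i=F_i$ for all $i$. The \emph{grid rank} $\gr(\cS)$ is the supremum of all such $k\ge0$.
\end{defn}

This is a variant of the local dp-rank of~\cite{GH}. It depends only on the traces on finite sets. A $k$-grid gives $\pi_\cS(kT)\ge(T+1)^k$, and hence
\begin{equation}\label{eq:lower}
\pi_\cS(t)=\Omega(t^k).
\end{equation}

\subsection{Least parameters}

In the rest of this section and in Section~\ref{sec:local}, $\MM$ is a monster model of an o-minimal theory. Given a definable family $(S_b)_{b\in Y}$ of subsets of $\MM^m$ and $a\in\MM^m$, we write
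\[D_a:=\{b\in Y:a\in S_b\}.\]
The \emph{atom} of $b\in Y$ over a finite set $A\subseteq\MM^m$ is $\{b'\in Y:S_{b'}\cap A=S_b\cap A\}$. Thus atoms correspond to traces. We need a consequence of the distality of o-minimal theories.

\begin{fact}[{\cite[Theorem 21]{CSi}}; see also {\cite[Fact 2.9]{CGS}}]\label{fact:distal}
Let $(S_b)_{b\in Y}$ be $\emptyset$-definable. There is a $\emptyset$-definable family $(X_c)_{c\in Q}$ of nonempty subsets of $Y$ such that, for every finite $A$ with $|A|\ge2$, every atom over $A$ is a finite union of sets $X_c$.
\end{fact}

To each nonempty definable $X\subseteq\MM^n$ we attach its \emph{leftmost type} $q_X$. This is an ultrafilter on the definable subsets of $\MM^n$, and it contains $X$. For $n=1$, put $Z\in q_X$ if $X\cap(-\infty,x]\subseteq Z$ for some $x\in X$. This defines an ultrafilter by o-minimality. For $n>1$, let $p$ be the projection onto the first $n-1$ coordinates, and put
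\[Z\in q_X\iff\{x\in p(X):Z_x\in q_{X_x}\}\in q_{p(X)},\]
where subscripts $x$ denote fibers. The condition $Z\in q_X$ is first-order in the parameters of $X$ and $Z$.

\begin{lem}\label{lem:left}
If $X'\subseteq X$ and $X'\in q_X$, then $q_{X'}=q_X$.
\end{lem}
\begin{proof}
For $n=1$, the two sets have a common nonempty initial segment. For $n>1$, the set $G:=\{x\in p(X):X'_x\in q_{X_x}\}$ belongs to $q_{p(X)}$ and is contained in $p(X')$. By induction, $q_{p(X')}=q_{p(X)}$, and $q_{X'_x}=q_{X_x}$ for all $x\in G$. The assertion follows.
\end{proof}

For a total preorder $\preceq$, we write $[c]$ for the class of all $c'$ with $c\preceq c'\preceq c$. If $\preceq$ is $\emptyset$-definable, then $[c]$ is an imaginary element.

\begin{prop}\label{prop:least}
Let $(S_b)_{b\in Y}$ be $\emptyset$-definable. There are a $\emptyset$-definable family $(S'_c)_{c\in Q}$ and a $\emptyset$-definable total preorder $\preceq$ on $Q$ such that:
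\begin{enumerate}
\item the two families have the same traces on every finite set;
\item $[c]=[c']$ implies $S'_c=S'_{c'}$;
\item for finite $A$ with $|A|\ge2$, every atom of $(S'_c)_{c\in Q}$ over $A$ has a least element.
\end{enumerate}
\end{prop}
\begin{proof}
Take $(X_c)_{c\in Q}$ from Fact~\ref{fact:distal}, and define
\[S'_c:=\{a:D_a\in q_{X_c}\},\qquad c\preceq c'\iff X_c\in q_{X_c\cup X_{c'}}.\]
Any two elements are comparable. For transitivity, suppose $c_1\preceq c_2\preceq c_3$. Write $X_i:=X_{c_i}$ and $q:=q_{X_1\cup X_2\cup X_3}$, and use Lemma~\ref{lem:left}. If $X_3\in q$, then $q=q_{X_2\cup X_3}$, so $X_2\in q$. If $X_2\in q$, then $q=q_{X_1\cup X_2}$, so $X_1\in q$. Thus $X_1\in q$ in every case. Hence $q_{X_1\cup X_3}=q$ and $c_1\preceq c_3$.

If $[c]=[c']$, then $q_{X_c}=q_{X_c\cup X_{c'}}=q_{X_{c'}}$, which gives (b).

Let $A$ be finite; for (a) we may also assume $|A|\ge2$. Each $q_{X_c}$ contains exactly one atom $X\subseteq Y$ over $A$, and $S'_c\cap A$ is the trace corresponding to $X$. Conversely, any atom $X$ is a finite union of sets $X_c$, and one of them belongs to $q_X$. For this $c$ we have $q_{X_c}=q_X\ni X$. This proves (a).

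Keep this $c$, and suppose $S'_{c'}\cap A=S'_c\cap A$, that is, $X\in q_{X_{c'}}$. The type $q:=q_{X\cup X_{c'}}$ contains $X$ or $X_{c'}$. In the second case $q=q_{X_{c'}}$, so again $X\in q$. Therefore $q=q_X\ni X_c$. It follows that $q_{X_c\cup X_{c'}}=q$, so $c\preceq c'$. This proves (c).
\end{proof}

\section{Local structure}\label{sec:local}

Throughout this section, the theory of $\MM$ is weakly locally modular.

\subsection{Cylinders and germs}

The next lemma takes the place of quantifier elimination.

\begin{lem}[Cylinder Lemma]\label{lem:cyl}
Let $C\subseteq E$ be small sets. Let $w$ be a tuple from $\dcl(E)$ that is generic over $C$, and let $u$ be a tuple generic over $E$. If $D\subseteq\MM^{|w|}\times\MM^{|u|}$ is $E$-definable, then on some box around $(w,u)$, membership in $D$ does not depend on the last $|u|$ coordinates.
\end{lem}
\begin{proof}
We may assume $|u|=1$. Indeed, we can treat each coordinate $u_i$ separately by adjoining the other coordinates of $u$ to both $w$ and $E$.

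Put $z_0:=(w,u)$, which is generic over $C$. Let $Z$ be the $E$-definable set of all $(w',u')$ such that $u'$ is a boundary point of the fiber $D_{w'}$. Since intervals are definably connected, it suffices to find a box around $z_0$ that misses $Z$. Suppose there is none. By compactness there is a complete type $p$ over $E$ that contains $Z$ and has realizations in every neighborhood of $z_0$. By Fact~\ref{fact:gen}(a), $p$ extends $\tp(z_0/C)$. Fix a realization $z=(w',u')$ of $p$. The fibers of $Z$ are finite, so $u'\in\dcl(Ew')$.

By weak local modularity there is $C'\supseteq C$ with $C'\ind_CEz$ and $z\ind_FE$, where $F:=\dcl(C'z)\cap\dcl(C'E)$. Let $g$ be a $C'$-definable map such that $g(z)$ is a basis of $F$ over $C'$. Then
\begin{equation}\label{eq:u}
u'\in\dcl(C',g(z),w'),
\end{equation}
and $r:=\dim(z/E)=\dim(z/C'E)=\dim(z/C'g(z))$. By restricting the domain of $g$, we may assume that its fibers have dimension at most $r$. Choose $X\in p$ of dimension $r$. Both $X$ and $g^{-1}(g(z))$ are $C'E$-definable, so by Fact~\ref{fact:gen}(d) they have the same germ at $z$.

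This germ is definable over $Ez$ and also over $C'z$, and $E\ind_{Cz}C'$. By Lemma~\ref{lem:im}(b), it equals $\Gamma(z)$ for some $C$-definable map $\Gamma$. Consequently, the germ of $X$ at any realization $z'$ of $p$ is $\Gamma(z')$.

We now move $g$ from $z$ to $z_0$. Choose $C''$ with $C''z_0\equiv_CC'z$ and $C''\ind_CEz_0$, and let $h$ be the $C''$-definable map corresponding to $g$. Since $z_0$ is generic over $C''$, the map $h$ is continuous near $z_0$. Moreover, for every $x$ near $z_0$, the germ of $h^{-1}(h(x))$ at $x$ is $\Gamma(x)$. Hence, for every realization $z'$ of $p$ close enough to $z_0$, the restriction of $h$ to $X$ is constant near $z'$. By Lemma~\ref{lem:im}(a), these values $h(z')$ lie in a finite set of $C''E$-definable points. By continuity, $h(z_0)$ lies in this set too.

Transporting~\eqref{eq:u} now gives $u\in\dcl(C'',h(z_0),w)\subseteq\dcl(C''E)$. Since $C''\ind_Eu$, we obtain $u\in\dcl(E)$, a contradiction.
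\end{proof}

\begin{lem}\label{lem:germs}
Let $(D_a)_{a\in\MM^m}$ be a $\emptyset$-definable family of subsets of a $\emptyset$-definable set $Q$. There are $r\ge1$ and a finite partition of $Q$ into $\emptyset$-definable sets such that, for each part $P$ and each $c\in P$, the sets $D_a\cap P$ have at most $r$ distinct germs at $c$.
\end{lem}
\begin{proof}
We use induction on $d=\dim Q$. By cell decomposition, we may assume that $Q$ is open in $\MM^d$. Let $b\in Q$ be generic. Given $a$, write $a=h(u)$, where $u$ is generic over $b$ and $h$ is $b$-definable. Apply Lemma~\ref{lem:cyl} to $\{(x,u'):x\in D_{h(u')}\}$, with $C=\emptyset$ and $E=w=b$. It shows that the germ of $D_{h(u')}$ at $b$ is constant for $u'$ near $u$. By Lemma~\ref{lem:im}(a), the germ of $D_a$ at $b$ is $b$-definable. The germs at $b$ therefore form a small interpretable set, which is finite by saturation.

By compactness, for some $r$ the $\emptyset$-definable set $R$ of points with more than $r$ germs has dimension less than $d$. Take $Q\setminus R$ as one part, and apply the induction hypothesis to $R$.
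\end{proof}

\subsection{Modular localization}

The following form of localization is in the spirit of~\cite{BV}. Here \emph{closed} means closed under $\dcl$.

\begin{lem}\label{lem:mod}
For every finite tuple $v$ there is a small set $N\ind v$ such that all closed sets $W,W'$ between $\dcl(N)$ and $\dcl(Nv)$ satisfy
\[\dim(W\cap W'/N)+\dim(WW'/N)=\dim(W/N)+\dim(W'/N).\]
\end{lem}
\begin{proof}
Suppose $N'\ind v$, and let $a,a'$ be finite tuples from $\dcl(N'v)$. Weak local modularity and extension give $N''\supseteq N'$ with $N''\ind v$ such that the identity holds over $N''$ for the closed sets generated by $a$ and $a'$.

The identity persists for this pair over every $N\supseteq N''$ with $N\ind v$. Indeed, tuples from $\dcl(N''v)$ have the same dimension over $N$ as over $N''$. This gives the inequality $\ge$, and $\le$ holds in any pregeometry.

Starting from $N_0=\emptyset$, obtain $N_{i+1}$ by treating all pairs from $\dcl(N_iv)$ in turn. Then $N=\bigcup_{i<\omega}N_i$ is as required.
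\end{proof}

\subsection{Locally least parameters}

Given a total preorder $\preceq$, call $b\in X$ \emph{locally least} in $X$ if $b\preceq x$ for all $x\in X$ in some neighborhood of $b$.

\begin{prop}\label{prop:local}
Let $(S_x)_{x\in U}$ be a $\emptyset$-definable family of grid rank at most $s$, where $U\subseteq\MM^d$. Let $\preceq$ be a $\emptyset$-definable total preorder on $U$. Suppose that $b\in U$ is generic and is locally least in its atom over a finite set $A$. Then $[b]$ is definable over at most $s$ elements of $A$.
\end{prop}
\begin{proof}
Take $N$ from Lemma~\ref{lem:mod} for the tuple $bA$. Let $\cL$ be the lattice of closed sets between $\dcl(N)$ and $\dcl(Nb)$. Bases and dimensions are taken over $N$. By Fact~\ref{fact:gen}(c), every basis of $\dcl(Nb)$ gives an $N$-definable system of coordinates near $b$.

Let $W\in\cL$, and let $g$ be an $N$-definable map such that $g(b)$ generates $W$. We say that a definable set $D$ \emph{factors through} $W$ if, for $x$ near $b$, the value $g(x)$ determines whether $x\in D$. This is independent of the choice of $g$ and is preserved when $W$ is enlarged. Indeed, $g(b)\in\dcl(Ng'(b))$ implies that $g=h\circ g'$ near $b$ for some $h$. In coordinates $(w,u)$ with $w$ a basis of $W$, it means that membership in $D$ is independent of the $u$-coordinates on some box.

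\medskip\noindent
\emph{Step 1. For $a\in A$, there is a least $W_a\in\cL$ through which $D_a$ factors, and $W_a\subseteq\dcl(Na)$.}

Choose coordinates $(w,u)$ with $w$ a basis of $\dcl(Nb)\cap\dcl(Na)$. By modularity, $u$ is generic over $Na$. Lemma~\ref{lem:cyl}, with $C=N$ and $E=Na$, shows that $D_a$ factors through $\dcl(Nb)\cap\dcl(Na)$.

Suppose next that $D_a$ factors through $W$ and $W'$. By modularity, there are coordinates $(w_0,w_1,w_2,u)$ in which $w_0$, $w_0w_1$ and $w_0w_2$ are bases of $W\cap W'$, $W$ and $W'$, respectively. On a small box, membership in $D_a$ is independent of $(w_2,u)$ and also of $(w_1,u)$. So $D_a$ factors through $W\cap W'$. Since $\cL$ has finite height, Step 1 follows.

\medskip
Let $W$ be the join of the $W_a$ for $a\in A$. Choose a minimal set $\{a_1,\dots,a_k\}\subseteq A$ such that $W$ is the join of $W_{a_1},\dots,W_{a_k}$.

\medskip\noindent
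\emph{Step 2. The class $[b]$ is definable over $a_1,\dots,a_k$.}

The atom of $b$ factors through $W$. Choose coordinates $(w,u)$ with $w$ a basis of $W$. For a small enough box $B$ around $u$, the set $\{w\}\times B$ lies in the atom and has $b$ as a least element. We may take the tuple $e$ of endpoints of $B$ generic over $NbA$. Then $[b]$ is definable over $New$, as the least class meeting $\{w\}\times B$. By Step 1 it is definable over $Nea_1\dots a_k$. It is also definable over $b$, and $Ne\ind_{a_1\dots a_k}b$. Now apply Lemma~\ref{lem:im}(b).

\medskip\noindent
\emph{Step 3. The family has a $k$-grid, so $k\le s$.}

By minimality, for each $i$ there is $u_i\in W_{a_i}$ outside the join of the $W_{a_j}$ with $j\ne i$. Choose $H_i\in\cL$ of dimension $d-1$ that contains this join but not $u_i$. Let $w$ now denote a basis of $\bigcap_iH_i$. Modularity gives $|w|\ge d-k$. The set $H_i$ contains $w$ and all $u_j$ with $j\ne i$, but not $u_i$. Hence $v:=(w,u_1,\dots,u_k)$ is a basis of $\dcl(Nb)$, and $H_i$ is generated by $w$ and the $u_j$ with $j\ne i$. We work in these coordinates.

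The set $D_{a_i}$ factors through $H_j$ for $j\ne i$, but not through $H_i$. So there is a box $B$ around $v$ on which, for every $i$, membership in $D_{a_i}$ is independent of the $u_j$-coordinates with $j\ne i$. On no box around $v$ is it independent of the $u_i$-coordinate. Take the endpoints $e$ of $B$ generic over $Nv$. Let $B'\subseteq B$ be a box around $v$ all of whose points realize $\tp(v/Ne)$.

Let $P_i$ be the set of $x\in B$ for which some $a\in\MM^m$ satisfies both of the following:
\begin{enumerate}[label=(\roman*)]
\item on $B$, membership in $D_a$ is independent of the $u_j$-coordinates with $j\ne i$;
\item on the line through $x$ in the $u_i$-direction, $x$ is a boundary point of $D_a$.
\end{enumerate}
The set $P_i$ is $Ne$-definable, and the choice $a=a_i$ shows that it meets $B'$. Therefore $B'\subseteq P_i$.

Consider the slice $\{w\}\times I_1\times\dots\times I_k$ of $B'$. For every $i$ and every $\xi\in I_i$, some $D_a$ meets this slice in a set of the form $\{x_i\in J\}$, where $J\subseteq I_i$ has $\xi$ as a boundary point. Each such $J$ has only finitely many boundary points. Given $T$, we can thus choose $T$ of these sets in succession, each having a boundary point that the earlier ones lack. They cut $I_i$ into at least $T+1$ Boolean atoms. Let $A_i$ consist of the corresponding elements $a$. For $x$ in the slice, $S_x\cap A_i$ depends only on $x_i$ and takes at least $T+1$ values. This gives a $k$-grid.
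\end{proof}

\section{Graphs defined by a function}\label{sec:an}

We regard $\cS_f$ as the edge set of a graph on $\RR^2$. The edge joining $(x,z)$ and $(y,z+f(x,y))$ has \emph{label} $(x,y)\in K$. For $H\subseteq K$, let $e_f(t;H)$ be the largest number of edges with labels in $H$ spanned by at most $t$ points. Write $e_f(t):=e_f(t;K)$. Since $\lfloor t/2\rfloor\le e_f(t)\le\pi_{\cS_f}(t)\le e_f(t)+t+1$, we have
\[\vc(\cS_f)=\limsup_{t\to\infty}\frac{\log e_f(t)}{\log t}.\]

A set of labels is itself a bipartite graph, whose vertices are abscissae. Each point lies on at most one edge with a given label. So a single label accounts for at most $t$ edges among $t$ points. Lifting an orientation of the labels to the edges gives the following more general bound.
\begin{itemize}
\item[$(*)$] If the subgraph of $H$ induced on the abscissae of a finite set $A$ has an orientation with out-degrees at most $L$, then $A$ spans at most $L|A|$ edges with labels in $H$.
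\end{itemize}

\subsection{Dense configurations}

The first lemma is a version of the usual lattice construction for incidences.

\begin{lem}\label{lem:poly}
If $f$ is a polynomial, then $\vc(\cS_f)>1$.
\end{lem}
\begin{proof}
Write $f$ as a combination of $m$ monomials of degree at most $D$, with coefficients $c_1,\dots,c_m$. For $N\ge1$, put $X:=\{0,1/N,\dots,1\}$ and
\[\Gamma:=\Big\{N^{-D}\sum_{i=1}^mc_in_i:n_i\in\ZZ,\ 0\le n_i\le(3N)^D\Big\}.\]
Then $f$ maps $X\times(2+X)$ into $\Gamma$, and $|\Gamma+\Gamma|\le2^m|\Gamma|$. The set
\[(X\times\Gamma)\cup\big((2+X)\times(\Gamma+\Gamma)\big)\]
has $t$ points, where $N\le t\le(1+2^m)(N+1)|\Gamma|=O(N^{Dm+1})$. It spans at least $(N+1)^2|\Gamma|=\Omega(Nt)$ edges. Hence $\vc(\cS_f)\ge1+1/(Dm+1)$.
\end{proof}

Next we thin out a dense configuration to a prescribed exponent, with control at every scale.

\begin{lem}\label{lem:thin}
For $1<\gamma<\beta$ there is a constant $C=C(\beta,\gamma)$ with the following property. Suppose $f:K\to\RR$ and $K'\subseteq K$ satisfy $\limsup_t\log e_f(t;K')/\log t\ge\beta$. Then for every $T$ there is a finite $H\subseteq K'$ such that
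\[e_f(t;H)\le Ct^\gamma\ \text{ for all }t,\qquad e_f(t;H)\ge t^\gamma\ \text{ for some }t>T.\]
\end{lem}
\begin{proof}
Put $\kappa:=(\beta-\gamma)/3$, and fix an integer $L>1/\kappa$. For arbitrarily large $n$, some set of at most $n$ points spans at least $n^{\beta-\kappa}$ edges with labels in $K'$. Keep each of these labels independently with probability $n^{-\kappa}$, and let $H'$ be the set of labels kept.

The number of surviving edges has mean $\mu\ge n^{\gamma+\kappa}$. Its variance is at most $n\mu=o(\mu^2)$, because each label accounts for at most $n$ edges. The probability that some $v$ abscissae, with $1\le v\le T$, span at least $Lv$ labels of $H'$ is at most
\[\sum_{v=1}^Tn^v2^{v^2}n^{-\kappa Lv}=o(1).\]
So for large $n$ we can choose $H'$ with $e_f(n;H')\ge n^{\gamma+\kappa}/2$ and with no such set of abscissae. Every nonempty subgraph of $H'$ on at most $T$ vertices then has a vertex of degree less than $2L$. Deleting such vertices one at a time orients the subgraph with out-degrees at most $2L$. By $(*)$,
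\begin{equation}\label{eq:small}
e_f(t;H')\le2Lt\quad\text{for }t\le T.
\end{equation}

For $H\subseteq H'$, put $\Phi(H):=\max_{t\ge1}e_f(t;H)/t^\gamma$. The maximum exists because $e_f(t;H)\le|H|t$. We have $\Phi(\emptyset)=0$, and $\Phi(H')\ge n^\kappa/2>2L$ for large $n$. Deleting one label lowers $\Phi$ by at most $1$. Hence a minimal $H\subseteq H'$ with $\Phi(H)>2L$ satisfies $\Phi(H)\le2L+1=:C$. By~\eqref{eq:small}, the maximum defining $\Phi(H)$ is attained at some $t>T$.
\end{proof}

\subsection{Free functions}

Call $f$ \emph{free} on $K'\subseteq K$ if every finite $H\subseteq K'$ satisfies
\[\dim_\QQ\operatorname{span}_\QQ f(H)\ge|H|-v(H),\]
where $v(H)$ is the number of abscissae occurring in $H$.

\begin{lem}\label{lem:free}
If $f$ is free on $K'$, then $e_f(t;K')\le t+t\log_2t$.
\end{lem}
\begin{proof}
Let $H\subseteq K'$ be the set of labels of the edges in question spanned by a given set of $t$ points. Form the $\QQ$-vector space $\RR\oplus\bigoplus_x\QQ\mathbf e_x$, with one new basis vector for each abscissa. To the label $c=(x,y)$ attach the set $\{f(c),\mathbf e_x,\mathbf e_y\}$. By freeness, the sets attached to any $j$ labels span a space of dimension at least $j$. By Rado's theorem~\cite{Rado}, this condition implies that the sets have a linearly independent system of representatives.

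Thus $H=H'\cup H''$, where the numbers $f(c)$ for $c\in H'$ are $\QQ$-linearly independent, and the labels in $H''$ are represented by distinct endpoints. By $(*)$, $H''$ accounts for at most $t$ edges.

Consider a connected component of the graph formed by the edges with labels in $H'$, and fix a root in it. A walk from the root gives a vector $(n_c)\in\ZZ^{H'}$, which counts the traversals of each label $c=(x,y)$ with sign $+$ from $x$ to $y$. The ordinate changes by $\sum n_cf(c)$ along the walk, so this vector depends only on the final point. It also determines the final point, since the abscissa can be read from $\sum n_c(\mathbf e_y-\mathbf e_x)$. So the component embeds in the grid graph on $\ZZ^{H'}$.

Finally, $t$ vertices of a grid graph span at most $t\log_2t$ edges. To see this, split them by a coordinate hyperplane into nonempty parts of sizes $t_1\le t_2$. The crossing edges form a matching, so by induction the total is at most $t_1\log_2t_1+t_2\log_2t_2+t_1\le t\log_2t$. Summing over the components finishes the proof.
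\end{proof}

A \emph{pattern} is a finite bipartite graph with $v$ vertices and $m$ ordered edges, together with an integer matrix $Z$ that has $m$ columns and rank greater than $v$. A \emph{placement} maps the two vertex classes to $[0,1]$ and $[2,3]$ in such a way that the edges become distinct labels $c_1,\dots,c_m$. We say that $f$ \emph{solves} the pattern at this placement if $Z(f(c_1),\dots,f(c_m))^{\mathsf T}=0$.

There are countably many patterns. If $f$ is not free on $K'$, then it solves some pattern at a placement with all labels in $K'$.

\begin{lem}\label{lem:perturb}
Fix a polynomial $f$, a finite set $H\subseteq K$, and finitely many patterns. There are polynomials $g$ that agree with $f$ on $H$ and solve none of these patterns at a placement with all labels outside $H$. They can be chosen arbitrarily close to $f$ on any given compact subset of $\mathbb C^2$.
\end{lem}
\begin{proof}
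Put $P(c):=\prod_{h\in H}\|c-h\|^2$, a polynomial whose real zero set is $H$. Let $\mathcal P$ be the space of real polynomials in two variables of degree at most $m_0$, where $m_0$ bounds the number of edges in the given patterns. We take $g=f+Pq$ with $q\in\mathcal P$.

Fix one of the patterns and a placement outside $H$. By interpolation, the affine map $q\mapsto(g(c_1),\dots,g(c_m))$ is onto $\RR^m$. So the $q$ for which $g$ solves the pattern at this placement form an affine subspace of codimension greater than $v$. The placements form a semialgebraic set of dimension at most $v$. Hence the $q$ that fail for some placement form a semialgebraic subset of $\mathcal P$ of positive codimension. Choose $q$ close to $0$ outside these finitely many subsets.
\end{proof}

\section{Sparse random graphs}\label{sec:random}

Fix an irrational $\alpha\in(0,1)$.

\begin{fact}\label{fact:SS}
There is a complete theory $T_\alpha$ of graphs, each of whose sentences holds in the random graph $G(n,n^{-\alpha})$ with probability tending to $1$~\cite{SS}. This theory is stable~\cite{BShi,BShe}.
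\end{fact}

\begin{lem}\label{lem:random}
Put $C:=3/\alpha$. With probability tending to $1$, the graph $G(n,n^{-\alpha})$ has at least $n^{2-\alpha}/4$ edges, and for every $t$, any $t$ vertices span at most $Ct^{2-\alpha}$ edges.
\end{lem}
\begin{proof}
The first assertion follows from Chebyshev's inequality. For the second, let $1\le t\le n$ and $m:=\lceil Ct^{2-\alpha}\rceil\ge Ct$. The probability that some $t$ vertices span at least $m$ edges is at most
\[
\Big(\frac{en}{t}\Big)^t\Big(\frac{et^2n^{-\alpha}}{2m}\Big)^m
\le\Big(\frac{en}{t}\Big)^t\Big(\frac{e}{2C}\Big(\frac tn\Big)^\alpha\Big)^{Ct}
\le\Big(\frac{t}{2n}\Big)^t.
\]
The sum of these bounds over $t$ is at most $2/n$.
\end{proof}

\begin{lem}\label{lem:union}
Let $(G_n)_{n\ge n_0}$ be graphs such that $G_n$ has $n$ vertices and each sentence of $T_\alpha$ holds in all but finitely many $G_n$. Let $M$ be their disjoint union, equipped with the edge relation and with the equivalence relation whose classes are the $G_n$. Then $M$ is stable.
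\end{lem}
\begin{proof}
Let $N\equiv M$. There are no edges between different classes of $N$, and there is at most one class of each finite size. Every infinite class is a model of $T_\alpha$, since $\mathrm{Th}(M)$ asserts each sentence of $T_\alpha$ for all sufficiently large classes.

Put $\lambda:=2^{\aleph_0}$, so that $T_\alpha$ is $\lambda$-stable. Let $B\subseteq N$ have size at most $\lambda$. Playing Ehrenfeucht--Fra\"iss\'e games class by class gives two facts. If an element lies in a class $P$ that meets $B$, then its type over $B$ is determined by $P$ and by its type over $B\cap P$ in the graph $P$. If it lies in an infinite class that misses $B$, then its type over $B$ is determined by its type over $\emptyset$ in that graph. Only countably many elements lie in finite classes. Hence $N$ realizes at most $\lambda$ one-variable types over $B$. As $N$ and $B$ were arbitrary, $\mathrm{Th}(M)$ is $\lambda$-stable.
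\end{proof}

\section{Proof of the main theorems}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Passing to an elementary extension changes neither $\pi_\cS$ nor $\gr(\cS)$. So we may work in $\MM$, with the parameters defining $\cS$ named. In any o-minimal structure, $\vc(\cS)\le n$ (see~\cite{JL} or~\cite[Theorem 1.1]{ADHMS}). By~\eqref{eq:lower}, $s:=\gr(\cS)$ satisfies $s\le n$, and $\pi_\cS(t)=\Omega(t^s)$.

For the upper bound, take $(S'_c)_{c\in Q}$ and $\preceq$ from Proposition~\ref{prop:least}. This family has the same shatter function and grid rank as $\cS$. From now on, atoms and the sets $D_a$ refer to it. Take $r$ and a partition of $Q$ from Lemma~\ref{lem:germs}. Let $\Omega_0$ be the $\emptyset$-definable set of tuples $(c,a_1,\dots,a_r)$ with the following property: if $P$ is the part containing $c$, then $c$ is locally least in the intersection of $P$ with its atom over $\{a_1,\dots,a_r\}$.

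Consider a tuple in $\Omega_0$. Let $b$ be a basis of $c$ over $\emptyset$. Then $c=h(b)$ for a continuous $\emptyset$-definable map $h$ from a neighborhood $U$ of $b$ into $P$. Pull back the family and the preorder along $h$. The resulting family has grid rank at most $s$, and $b$ is locally least in its atom over $\{a_1,\dots,a_r\}$. By Proposition~\ref{prop:local}, $[c]$ is definable over at most $s$ of the $a_i$. By compactness, there are finitely many $\emptyset$-definable partial maps $F_1,\dots,F_\ell$ such that every tuple in $\Omega_0$ satisfies
\begin{equation}\label{eq:code}
[c]=F_j(a_{i_1},\dots,a_{i_s})\quad\text{for some }j,i_1,\dots,i_s.
\end{equation}

Now let $|A|=t\ge2$, and let $c$ be a least element of an atom over $A$. Let $P$ be the part containing $c$. Choose $a_1,\dots,a_r\in A$ representing all germs at $c$ of the sets $D_a\cap P$ with $a\in A$. Near $c$ in $P$, the atom of $c$ over $A$ coincides with its atom over $\{a_1,\dots,a_r\}$. So $(c,a_1,\dots,a_r)\in\Omega_0$, and by~\eqref{eq:code} there are at most $\ell t^s$ possibilities for $[c]$. The class $[c]$ determines the trace, so $\pi_\cS(t)\le\ell t^s$.
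\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:char}]
Theorem~\ref{thm:main} gives (a)$\Rightarrow$(b), and (b)$\Rightarrow$(c) is clear. Suppose (a) fails. By Fact~\ref{fact:tri}, an elementary extension of $M$ defines an ordered field, and hence so does $M$. Consider the set system of incident point-line pairs in the plane over this field. The Szemer\'edi--Trotter theorem~\cite{ST} transfers to real closed fields, and so to all ordered fields. It is sharp for integer configurations. Hence this set system has VC-density $4/3$, as in~\cite[Proposition 4.6]{ADHMS}, and (c) fails.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:an}]
Part (a) follows from Lemma~\ref{lem:poly}, and parts (a) and (b) together imply the first assertion. It remains to prove (b). Fix $1<\gamma<\beta$, and take $C$ from Lemma~\ref{lem:thin}.

For $j\ge1$, put $I_j:=[4^{-j},2\cdot4^{-j}]$ and $K_j:=I_j\times(2+I_j)$. The intervals $I_j$ are pairwise disjoint, and the boxes $K_j$ converge to $c_\infty:=(0,2)$. An affine change of abscissae maps $K_j$ onto $K$ and takes polynomials to polynomials. So every polynomial $g$ satisfies
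\begin{equation}\label{eq:box}
\limsup_{t\to\infty}\frac{\log e_g(t;K_j)}{\log t}\ge\beta.
\end{equation}

Enumerate the patterns as $\rho_1,\rho_2,\dots$. Start with $f_0:=0$ and $\eps_0:=1$. At stage $j\ge1$, write $H_{<j}:=H_1\cup\dots\cup H_{j-1}$ and make the following three choices.
\begin{enumerate}[label=(\roman*)]
\item By Lemma~\ref{lem:perturb}, choose a polynomial $f_j$ that agrees with $f_{j-1}$ on $H_{<j}$ and solves none of $\rho_1,\dots,\rho_j$ at a placement outside $H_{<j}$. Require also that $|f_j-f_{j-1}|\le\eps_{j-1}/2$ on the complex polydisc $|x|,|y|\le j+3$.
\item For each of $\rho_1,\dots,\rho_j$, the placements whose labels are at distance at least $1/j$ from one another and from $H_{<j}$ form a compact set. Choose $0<\eps_j\le\eps_{j-1}/2$ so that no function within $\eps_j$ of $f_j$ on $K$ solves any of these patterns at such a placement.
\item By~\eqref{eq:box} and Lemma~\ref{lem:thin}, choose a finite $H_j\subseteq K_j$ such that $e_{f_j}(t;H_j)\le Ct^\gamma$ for all $t$, and $e_{f_j}(t;H_j)\ge t^\gamma$ for some $t>j$.
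\end{enumerate}
The $f_j$ converge locally uniformly on $\mathbb C^2$ to an entire function $f$ that is real on $K$. For every $j$, we have $|f-f_j|\le\eps_j$ on $K$ and $f=f_j$ on $H_j$. In particular, $e_f(t)\ge t^\gamma$ for arbitrarily large $t$.

The set $H:=\{c_\infty\}\cup\bigcup_jH_j$ is closed. We claim that $f$ is free on $K\setminus H$. Otherwise $f$ solves some $\rho_i$ at a placement outside $H$. Its labels are at positive distance from one another and from $H$, which contradicts (ii) for large $j$.

Finally, consider any $t$ points, and let $t_j$ of them have abscissa in $I_j\cup(2+I_j)$. Count separately the edges with labels in the sets $H_j$, with label $c_\infty$, and with labels outside $H$. By (iii) and Lemma~\ref{lem:free}, the total is at most
\[\sum_jCt_j^\gamma+t+(t+t\log_2t)=O(t^\gamma),\]
since $\sum_jt_j\le t$. Hence $\vc(\cS_f)=\gamma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stable}]
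Put $\alpha:=2-\gamma$. By Fact~\ref{fact:SS} and a diagonal argument, we can choose graphs $(G_n)_{n\ge n_0}$ that satisfy both the conclusion of Lemma~\ref{lem:random} and the hypothesis of Lemma~\ref{lem:union}. Their disjoint union $M$ is stable. Let $\cS$ be its set of edges, viewed as two-element sets.

A set of $t$ vertices, of which $t_n$ lie in $G_n$, spans at most $\sum_nCt_n^\gamma\le Ct^\gamma$ edges. So $\pi_\cS(t)\le Ct^\gamma+t+1$. For $t\ge n_0$, the vertex set of $G_t$ shows that $\pi_\cS(t)\ge t^\gamma/4$.
\end{proof}

\appendix
\section{Model theoretic preliminaries}\label{app}

Let $\MM$ be a monster model of an o-minimal theory. Parameter sets are small subsets of $\MM$. The operator $\dcl$ is a pregeometry, with dimension $\dim(\cdot/C)$ and independence relation $\ind$. A tuple $b\in\MM^d$ is \emph{generic} over $C$ if $\dim(b/C)=d$. A \emph{box} is a product of open intervals.

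\subsection{Generic points and germs}

The following facts are standard consequences of saturation, cell decomposition and dimension theory~\cite[Chapters 3 and 4]{vdD}. None of them needs a group operation.

\begin{fact}\label{fact:gen}
\leavevmode
\begin{enumerate}
\item If $b$ is generic over $C$, then all points of some neighborhood of $b$ realize $\tp(b/C)$. Every $C$-definable map into some $\MM^l$ that is defined at $b$ is continuous near $b$.
\item Every neighborhood of a point contains a box around that point whose tuple of endpoints is generic over any prescribed small set.
\item If $b$ and $b'$ are generic over $C$ and $\dcl(Cb)=\dcl(Cb')$, then a $C$-definable homeomorphism maps a neighborhood of $b$ onto a neighborhood of $b'$ and sends $b$ to $b'$.
\item If $X,X'$ are $C$-definable sets containing $z$ and $\dim X=\dim(z/C)$, then $X\subseteq X'$ near $z$.
\end{enumerate}
\end{fact}

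Part (d) holds because the frontier of $X\setminus X'$ has smaller dimension than $X$.

Two sets have the same \emph{germ} at $z$ if they agree near $z$. Within a $\emptyset$-definable family of sets, a germ together with its base point is an imaginary element. Any finitely many definable families can be included in one such family.

\begin{lem}\label{lem:im}
\leavevmode
\begin{enumerate}
\item Let $F$ be a $C$-definable map from a subset of $\MM^d$ to an imaginary sort. At points near which $F$ is constant on its domain, $F$ takes only finitely many values, and each of them is definable over $C$.
\item If an imaginary element is definable over $CE_1$ and over $CE_2$, and $E_1\ind_CE_2$, then it is definable over $C$.
\end{enumerate}
\end{lem}
\begin{proof}
For (a), decompose the set of such points into finitely many $C$-definable cells. Cells are definably connected, so $F$ is constant on each of them.

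For (b), write the element as $F_1(c_1)=F_2(c_2)$, where $F_i$ is $C$-definable and $c_i$ is a tuple from $E_i$ that is generic over $C$. Then $(c_1,c_2)$ is generic over $C$, so $F_1(x_1)=F_2(x_2)$ on a box around it. Thus $F_1$ is constant near $c_1$, and (a) applies.
\end{proof}

\subsection{Weak local modularity}

Following~\cite{BV}, the theory of $\MM$, or any of its models, is \emph{weakly locally modular} if for all small $A,B$ there is a small $C'\ind AB$ such that
\[A\ind_{\dcl(AC')\cap\dcl(BC')}B.\]
Applying this to $AC$ and $BC$ gives the version over a base $C$, in which $C'\supseteq C$ and $C'\ind_CAB$. In particular, naming parameters preserves the property.

\begin{fact}[\cite{PS,BV}; see {\cite[Fact 5.10]{BCSTT}}]\label{fact:tri}
An o-minimal theory fails to be weakly locally modular if and only if its monster model defines a real closed field.
\end{fact}

\end{document}
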